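\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Positive currents on Fano and Calabi--Yau threefolds]{On the Hodge conjecture for positive currents on Fano and Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Demailly's Hodge conjecture for positive currents predicts that strongly positive closed currents with Hodge class are limits of effective cycles. Babaee and Huh refuted it on a fourfold by means of the Hodge index theorem. We show that on Fano and Calabi--Yau threefolds a pointwise Hodge index inequality is a sufficient condition: every closed $(2,2)$-form that satisfies it is a weak limit of positive multiples of smooth algebraic curves. This applies, for instance, to every balanced metric that is quarter-pinched with respect to a K\"ahler metric. Conversely, these forms are dense in the closed cone of currents generated by nef curves on smooth very ample surfaces. The proof rests on a Lefschetz theorem with $L^2$ estimates for Donaldson hypersurfaces, and on the density of Noether--Lefschetz loci.
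\end{abstract}

\maketitle

\section{Introduction}

This article concerns the case of Demailly's Hodge conjecture for positive currents that the tropical counterexamples do not reach, namely currents of bidimension $(1,1)$. We begin with some terminology, for which our reference is \cite[Chapter III]{DemaillyBook}.

Let $X$ be a smooth complex projective variety of dimension $n=p+q$. A \emph{current of bidimension $(p,p)$} on $X$ is a continuous linear functional on smooth $(p,p)$-forms. Currents \emph{converge weakly} if their values on each form converge. Smooth $(q,q)$-forms are examples of currents, and so are the integration currents $[Z]$ of $p$-dimensional subvarieties. If $S\subseteq X$ is a smooth surface and $\theta$ is a $(1,1)$-form on $S$, we write $[S]\wedge\theta$ for the current of bidimension $(1,1)$ given by
\[
\varphi\longmapsto\int_S\theta\wedge\varphi .
\]
A current is \emph{strongly positive} if it is nonnegative on all forms that are nonnegative on complex $p$-planes. When $p=1$ or $q=1$ we simply say \emph{positive}. Demailly \cite{DemaillyHodge} considered the following statement.
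\begin{enumerate}
\item[($\mathrm{HC}^+$)] Every strongly positive closed current of bidimension $(p,p)$ on $X$, with class in the real span of the Hodge classes, is a weak limit of effective cycles with real coefficients.
\end{enumerate}
He proved that $\mathrm{HC}^+$ implies the Hodge conjecture, and that it holds for $q=1$. Babaee and Huh \cite{BH} disproved it for $p=q=2$, and Adiprasito and Babaee \cite{AB} did so for all $p,q\ge2$. The obstruction in these examples is the Hodge index theorem on the approximating subvarieties, which imposes nothing when $p=1$.

On the positive side, Coman and Marinescu \cite{CM} approximate powers of curvature currents by complete intersections. Babaee \cite{Babaee} recently showed that all closed forms in an explicit uniform ball around a power of a K\"ahler form pass the Hodge index test. He used this to reformulate the Hodge conjecture in terms of approximation by cycles with coefficients of either sign.

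We show that, for curves in Fano and Calabi--Yau threefolds, a pointwise Hodge index inequality suffices for approximation by \emph{effective} cycles. From now on $X$ is a threefold. If $\omega$ is a K\"ahler form, every real $(2,2)$-form $T$ can be written uniquely as $T=\omega\wedge\beta$. The $(1,1)$-form $\beta$ is usually not closed, even when $T$ is. At each point, the quadratic form $\beta\mapsto\omega\wedge\beta^2$ has signature $(1,8)$, which explains the following term.

\begin{definition}\label{DefTimelike}
A smooth closed real $(2,2)$-form $T$ on $X$ is \emph{timelike} if there is a K\"ahler form $\omega$, with class in $\mathrm{NS}(X)_\mathbb{R}$, such that at every point
\[
T=\omega\wedge\beta,\qquad \omega^2\wedge\beta>0,\qquad \omega\wedge\beta^2>0 .
\]
\end{definition}

If $\omega$ were a surface and $T$ a curve on it, these inequalities would say that the curve has positive degree and positive self-intersection. By a \emph{Calabi--Yau threefold} we mean a smooth projective threefold with $K_X\simeq\mathcal{O}_X$ and $H^2(X,\mathcal{O}_X)=0$. On Fano and Calabi--Yau threefolds, the conditions on cohomology classes in $\mathrm{HC}^+$ and in Definition \ref{DefTimelike} are automatic. Our main result is the following.

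\begin{theorem}\label{Main}
Let $X$ be a smooth Fano or Calabi--Yau threefold. The following conditions on a current $\mathscr{T}$ of bidimension $(1,1)$ on $X$ are equivalent.
\begin{enumerate}[(1)]
\item $\mathscr{T}$ is a weak limit of timelike forms.
\item $\mathscr{T}$ is a weak limit of currents $\lambda_i[C_i]$, where $\lambda_i>0$ and $C_i$ is a smooth irreducible very ample curve on a smooth very ample surface in $X$.
\item $\mathscr{T}$ is a weak limit of currents $\sum_j\lambda_{ij}[C_{ij}]$, where $\lambda_{ij}>0$ and each $C_{ij}$ is a nef curve on some smooth very ample surface in $X$.
\end{enumerate}
In particular, every timelike form on $X$ satisfies $\mathrm{HC}^+$.
\end{theorem}

Thus $\mathrm{HC}^+$ holds on a cone of closed forms that is open for the uniform norm, and whose aperture depends neither on $X$ nor on $\omega$.

\begin{corollary}\label{Pinching}
Let $\omega$ be any K\"ahler form on a smooth Fano or Calabi--Yau threefold. Each of the following is a weak limit of positive multiples of smooth irreducible curves:
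\begin{enumerate}[(1)]
\item every continuous closed real $(2,2)$-form $T$ with $|T-\omega^2|_\omega\le2$ at all points;
\item the square $\gamma^2$ of every balanced Hermitian metric $\gamma$ whose largest eigenvalue with respect to $\omega$ is, at each point, at most four times the smallest.
\end{enumerate}
\end{corollary}

Here \emph{balanced} means $d(\gamma^2)=0$. The ball in (1) contains the one in \cite[Theorem B]{Babaee}, which has radius $1$. Theorem \ref{Main} does not settle $\mathrm{HC}^+$ in full on these threefolds: we do not prove that every positive closed current is a limit of timelike forms.

In Section \ref{SectionTimelike} we study the timelike condition. We show that, after adding rapid oscillations to $\omega$ and $T$, the form $\beta$ becomes positive definite outside a set of small measure.

The main difficulty is that $\beta$ is not closed, and so is not the curvature of any line bundle. In Section \ref{SectionLefschetz} we show that $\beta$ nevertheless becomes almost closed on the uniformly transverse hypersurfaces of Donaldson \cite{Donaldson}.

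\begin{theorem}\label{Lefschetz}
Let $L$ be a Hermitian line bundle on a smooth projective threefold $X$, with positive Chern form $\omega$, and let $S_k\in|kL|$ be Donaldson hypersurfaces. Let $\beta$ be a smooth real $(1,1)$-form on $X$ such that $\omega\wedge\beta$ is closed. Then there are smooth closed real $(1,1)$-forms $\theta_k$ on $S_k$ with
\[
\int_{S_k}|\theta_k-\beta|_\omega^2\ \omega^2=O(1)\qquad\text{as }k\to\infty .
\]
\end{theorem}

The area of $S_k$ is proportional to $k$, so the mean square error tends to zero. In Section \ref{SectionSurfaces} we replace $\theta_k$ by a K\"ahler form, and we prove a converse. The result holds on all threefolds.

\begin{theorem}\label{Surfaces}
On any smooth projective threefold, the following two sets of currents have the same weak closure, and this closure is a convex cone:
\begin{enumerate}[(1)]
\item the timelike forms;
\item the currents $[S]\wedge\theta$, where $S$ is a smooth very ample surface and $\theta$ is a K\"ahler form on $S$.
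\end{enumerate}
\end{theorem}

The class of $\theta$ need not come from $X$, and need not be algebraic on $S$. In Section \ref{SectionLast} we make it rational by moving $S$ slightly. For this we use the infinitesimal criterion that Voisin \cite{Voisin} verified in her proof of the integral Hodge conjecture for uniruled and Calabi--Yau threefolds. This is the only step that uses the hypothesis on $K_X$.

We normalize $dd^c=\frac{i}{\pi}\partial\bar\partial$. The weak topology is metrizable on positive currents of bounded mass, so all closures below are sequential closures.

\section{Timelike forms}\label{SectionTimelike}

\subsection{}

Let $\omega$ be a positive definite $(1,1)$-form and $T=\omega\wedge\beta$ a real $(2,2)$-form on a complex vector space of dimension three. We call the pair $(\omega,T)$ \emph{timelike} if the inequalities in Definition \ref{DefTimelike} hold, and \emph{definite} if $\beta$ is positive definite. Both conditions are open.

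In suitable linear coordinates, with $e_j=\frac i2\,dz_j\wedge d\bar z_j$, we have
\[
\omega=\sum_j e_j,\qquad \beta=\sum_j b_je_j,\qquad
T=t_1\,e_2\wedge e_3+t_2\,e_1\wedge e_3+t_3\,e_1\wedge e_2 .
\]
Let $\sigma_1,\sigma_2$ be the first two elementary symmetric functions of the $b_j$. Then $t_j=\sigma_1-b_j$, and the pair is timelike if and only if $\sigma_1>0$ and $\sigma_2>0$. We call the $t_j$ the \emph{eigenvalues} of $T$ with respect to $\omega$, and note that $|T|_\omega^2=\sum_j t_j^2$.

\begin{lemma}\label{Heron}
The following conditions are equivalent.
\begin{enumerate}[(1)]
\item The pair $(\omega,T)$ is timelike.
\item $t_1+t_2+t_3>\sqrt2\,|T|_\omega$.
\item The $t_j$ are positive, and $\sqrt{t_1},\sqrt{t_2},\sqrt{t_3}$ satisfy the strict triangle inequalities.
\end{enumerate}
\end{lemma}

\begin{proof}
The identities
\begin{equation}\label{HeronIdentity}
2\sigma_1=\sum_j t_j,\qquad 4\sigma_2=\Big(\sum_jt_j\Big)^2-2\sum_jt_j^2
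\end{equation}
show that (1) and (2) are equivalent. If (1) holds, then $\sigma_1^2=\sum_jb_j^2+2\sigma_2$ exceeds each $b_j^2$, so the $t_j$ are positive. For positive $t_j$, the expression for $4\sigma_2$ is Heron's polynomial in the $\sqrt{t_j}$. It is positive exactly when the strict triangle inequalities hold.
\end{proof}

Triangle inequalities among square roots also govern the classes of irreducible surfaces in $(\mathbb{P}^1)^4$, see \cite{HHMWW}.

\begin{lemma}\label{Splitting}
Let $(\omega,T)$ be a timelike pair. There are a nonzero linear function $z$, a real $(1,1)$-form $A$, and numbers $h_-<0<h_+$ such that, with $e=\frac i2\,dz\wedge d\bar z$, both pairs
\[
(\omega+h_\pm e,\ T+h_\pm e\wedge A)
\]
are definite.
\end{lemma}

\begin{proof}
If $\beta$ is positive definite, take $A=\beta$ and $h_\pm$ small. Otherwise the positivity of the $t_j$ lets us order the eigenvalues so that $b_1\le0<b_2\le b_3$. The restriction of $\beta$ to any complex plane has trace at least $b_1+b_2>0$. As the plane varies, the determinant of the restriction takes every value between $b_1b_2\le0$ and $b_2b_3>0$. We may therefore choose new orthonormal coordinates in which
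\[
\beta=\begin{pmatrix}B_0&m\\ m^*&c_0\end{pmatrix},\qquad B_0>0,\qquad \det B_0<\sigma_2 ,
\]
where $B_0$ is a $2\times2$ block. Put $\tau=\operatorname{tr}B_0$. Since $\sigma_2=\det B_0+\tau c_0-|m|^2$, we have $c_0>|m|^2/\tau$.

The infimum of $m^*B^{-1}m$ over positive definite $B$ of trace $\tau$ is $|m|^2/\tau$. Hence there are a positive definite $B_1$ of trace $\tau$ and a number $c_1$ with
\[
m^*B_1^{-1}m<c_1<c_0 .
\]
Choose $0<\mu<1$ with $B_0-\mu B_1>0$. For $y>0$, define $B(y)$ and $c(y)$ by requiring that $\big(yB(y),c(y)\big)$ be the affine function of $y$ with value $(\mu B_1,c_1)$ at $y=\mu$ and value $(B_0,c_0)$ at $y=1$. Then $\operatorname{tr}B(y)=\tau$ for all $y$. Set
\[
\beta(y)=\begin{pmatrix}B(y)&m\\ m^*&c(y)\end{pmatrix}.
\]
Take $z=z_3$, write $\omega=\omega'+e$, and regard the blocks as $(1,1)$-forms. Then
\[
(\omega'+ye)\wedge\beta(y)=\tau\,e_1\wedge e_2+\omega'\wedge(m+m^*)+e\wedge\big(yB(y)+c(y)\omega'\big).
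\]
The right-hand side equals $T+(y-1)e\wedge A$ for a form $A$ independent of $y$. The form $\beta(\mu)$ is positive definite by the choice of $c_1$. As $y\to\infty$, we have
\[
B(y)\longrightarrow\frac{B_0-\mu B_1}{1-\mu}>0,\qquad c(y)\longrightarrow+\infty ,
\]
so $\beta(y)$ is positive definite for some $y>1$. Take $h_-=\mu-1$ and $h_+=y-1$.
\end{proof}

\subsection{}

We now let a timelike form oscillate between the two states in Lemma \ref{Splitting}. The device is the basic step of convex integration \cite{Gromov}.

\begin{proposition}\label{Oscillation}
Let $T$ be a timelike form on $X$ with respect to $\omega$. There is a constant $c>1$ with the following property. For every $\delta>0$ and every weak neighborhood $\mathscr{U}$ of $T$, there are a K\"ahler form $\tilde\omega$ cohomologous to $\omega$, a smooth closed real form $\tilde T=\tilde\omega\wedge\tilde\beta$ in $\mathscr{U}$, and a continuous $(1,1)$-form $\gamma$ such that
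\[
c^{-1}\omega\le\tilde\omega\le c\,\omega,\qquad c^{-1}\tilde\omega\le\gamma\le c\,\tilde\omega,\qquad \int_X|\tilde\beta-\gamma|_{\tilde\omega}^2\ \tilde\omega^3<\delta .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{Splitting} at a point of $X$. In local holomorphic coordinates, regard $z$ as a linear function and $e,A$ as forms with constant coefficients. The two pairs remain definite on the closure of a small ball. Cover $X$ by finitely many such balls $U_j$, with data $z_j,e_j,A_j,h_{j,\pm}$. For $h\in[h_{j,-},h_{j,+}]$, the form $\omega+he_j$ is positive definite on $\overline{U_j}$. Write
\[
T+he_j\wedge A_j=(\omega+he_j)\wedge\beta_{j,h}.
\]
By compactness, there is $c>1$ such that the following hold on $\overline{U_j}$, for all $j$ and all such $h$:
\begin{enumerate}[(a)]
\item $c^{-1}\omega<\omega+he_j<c\,\omega$;
\item the eigenvalues of $\beta_{j,h}$ with respect to $\omega+he_j$ lie in $(-c,c)$;
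\item these eigenvalues lie in $(c^{-1},c)$ when $h=h_{j,\pm}$.
\end{enumerate}

The open sets $V_j=U_j\setminus\bigcup_{i<j}\overline{U_i}$ are disjoint and cover $X$ up to a null set. Choose smooth functions $0\le\chi_j\le1$ with compact support in $V_j$, equal to $1$ outside a subset of $V_j$ of small measure. Choose smooth periodic functions $h_j:\mathbb{R}\to[h_{j,-},h_{j,+}]$ of mean zero, which take only the values $h_{j,\pm}$ outside a small fraction of the period. Let $g_j$ be periodic with $g_j''=2\pi h_j$. For $r>0$, put
\[
u_j=r^2\chi_j\,g_j\Big(\frac{\operatorname{Re}z_j}{r}\Big),\qquad
\tilde\omega=\omega+\sum_jdd^cu_j,\qquad
\tilde T=T+\sum_jdd^cu_j\wedge A_j .
\]
Both forms are closed, and $\tilde T\to T$ weakly as $r\to0$. Moreover
\[
dd^cu_j=\chi_j\,h_j\Big(\frac{\operatorname{Re}z_j}{r}\Big)e_j+O(r).
\]
Hence, for small $r$, the pair $(\tilde\omega,\tilde\beta)$ satisfies the bounds in (a) and (b) everywhere. It satisfies those in (c) outside a set whose measure can be made as small as we wish. Let $\gamma$ be obtained from $\tilde\beta$ by replacing each eigenvalue with the nearest point of $[c^{-1},c]$.
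\end{proof}

\section{A Lefschetz theorem with estimates}\label{SectionLefschetz}

In this section we prove Theorem \ref{Lefschetz}.

\subsection{}

Let $L$ be a Hermitian line bundle on $X$ with positive Chern form $\omega$. Throughout this section, norms are taken with respect to the rescaled metric
\[
\omega_k=k\omega,
\]
and $C$ denotes constants independent of $k$. We use the K\"ahler case of Donaldson's transversality theorem \cite[Section 6]{Donaldson}; see also \cite[Theorem 5]{SenaDias}.

\begin{theorem}[Donaldson]
There is $\eta>0$ such that, for all large $k$, the bundle $L^k$ has a holomorphic section $s$ with $|s|\le1$ everywhere, and with $|\nabla s|\ge\eta$ wherever $|s|\le\eta$.
\end{theorem}

The zero set $S=S_k$ of $s$ is the \emph{Donaldson hypersurface}. It is smooth and connected, and its volume for $\omega_k$ is $O(k^3)$. We write $\|\cdot\|_S$ for the $L^2$ norm on $S$. For a form $v$ on $X$ with values in $\mathbb{C}$ or in $L^k$, set
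\[
D=\bar\partial+\bar\partial^*,\qquad \Delta=D^2,\qquad \|v\|_m=\|(1+\Delta)^{m/2}v\|_{L^2(X)} .
\]
Thus, for all real $m$,
\begin{equation}\label{Step}
\|v\|_{m+1}^2=\|v\|_m^2+\|Dv\|_m^2 .
\end{equation}

The geometry of $(X,\omega_k,L^k)$ is bounded uniformly in $k$. By local elliptic estimates, the norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are therefore uniformly equivalent to the Sobolev norms defined by covariant derivatives. By Cauchy's estimates, each covariant derivative of $s$ is uniformly bounded. By duality and interpolation, multiplication by $s$ and contraction with $\nabla s$ are then uniformly bounded for $\|\cdot\|_m$ when $|m|\le1$.

Cover $X$ by $O(k^3)$ balls of a fixed small radius, with bounded overlap. On each ball, either $|s|\ge\eta/2$, or $s$ is represented in a suitable frame by a coordinate function of a holomorphic chart with uniform bounds. Since $\log|z|$ is locally square integrable, and since $H^{3/2}$ has traces in real codimension two, summing over the balls gives
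\begin{equation}\label{Trace}
\big\|\log|s|\big\|_0\le Ck^{3/2},\qquad \int_S|v|^2\,\omega_k^2\le C\|v\|_{3/2}^2 .
\end{equation}
For the second estimate, the sum of the squared local $H^{3/2}$ norms is bounded by interpolating between $m=1$ and $m=2$. The first estimate and the Poincar\'e--Lelong formula $[S]=\omega_k+dd^c\log|s|$ show that
\begin{equation}\label{Equidistribution}
\frac1k[S_k]\longrightarrow\omega .
\end{equation}
As the currents are positive, this convergence holds against continuous forms.

We also need two spectral bounds. On scalar forms, the nonzero eigenvalues of $\Delta$ are at least $1/(Ck)$, by scaling. So if $\varphi$ is orthogonal to the harmonic forms, then \eqref{Step} and \eqref{Trace} give
\begin{equation}\label{AmbientPoincare}
\|\varphi\|_S\le C\|\varphi\|_2\le Ck^{1/2}\|D\varphi\|_1 .
\end{equation}
On $L^k$-valued $(3,j)$-forms with $j\ge1$, the Bochner--Kodaira--Nakano identity gives
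\begin{equation}\label{Gap}
\Delta\ge C^{-1}.
\end{equation}

\subsection{}

The next proposition says that $\bar\partial$ can be solved on $S$ with bounds, after testing only against forms defined on all of $X$.

\begin{proposition}\label{Dbar}
Let $j\in\{1,2\}$, and let $\xi$ be a smooth $\bar\partial$-closed $(2,j)$-form on $S$. Suppose that $\|\xi\|_S\le M$, and that
\[
\Big|\int_S\xi\wedge\varphi\Big|\le M\|D\varphi\|_1
\]
for every smooth $(0,2-j)$-form $\varphi$ on $X$. Then $\xi=\bar\partial\kappa$ for a smooth form $\kappa$ on $S$ with $\|\kappa\|_S\le CM$.
\end{proposition}

\begin{proof}
Let $\iota:S\to X$ be the inclusion, and let $G$ denote the Green operator of $\Delta$. The current $\iota_*\xi$ has bidegree $(3,j+1)$. It is $\bar\partial$-closed, and by hypothesis it vanishes on harmonic forms. Hence
\[
u=\bar\partial^*G\,\iota_*\xi\qquad\text{satisfies}\qquad \bar\partial u=\iota_*\xi,\quad \bar\partial^*u=0 .
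\]
Let $\psi$ be a smooth $(0,3-j)$-form, and put $\varphi=G\bar\partial^*\psi$. Then $\int_Xu\wedge\psi=\pm\int_S\xi\wedge\varphi$. The form $D\varphi$ is the orthogonal projection of $\psi$ to the $\bar\partial$-exact forms, and this projection commutes with $\Delta$. So $\|D\varphi\|_1\le\|\psi\|_1$, and it follows that $\|u\|_{-1}\le CM$. By \eqref{Trace} and duality, we also have $\|\iota_*\xi\|_{-3/2}\le CM$. Now \eqref{Step} gives
\[
\|u\|_{-1/2}\le CM .
\]

The kernel of $\bar\partial^*G$ is $O(\operatorname{dist}^{-5})$, and $S$ has real dimension four. Thus $u$ is an integrable form of size $O(1/\operatorname{dist}(\cdot,S))$, and the $L^k$-valued $(3,j)$-form $w=su$ is bounded. We use this fact only qualitatively. We have $\bar\partial w=s\,\iota_*\xi=0$. Since $\bar\partial^*u=0$, the form $\bar\partial^*w$ is a contraction of $u$ with $\nabla s$. Therefore
\[
\|w\|_{1/2}^2=\|w\|_{-1/2}^2+\|Dw\|_{-1/2}^2\le C\|u\|_{-1/2}^2\le CM^2 .
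\]
By \eqref{Gap} and \eqref{Step}, the $L^k$-valued $(3,j-1)$-form $v=\bar\partial^*Gw$ satisfies
\[
\bar\partial v=w,\qquad \|v\|_{3/2}\le C\|w\|_{1/2}\le CM .
\]
Since $w$ is bounded, $v$ lies in $W^{1,p}$ for all finite $p$, and in particular is continuous.

Let $\rho$ be the Poincar\'e residue of $v/s$ along $S$. It is a continuous $(2,j-1)$-form on $S$ with $|\rho|\le C|v|/|\nabla s|$, so $\|\rho\|_S\le CM$ by \eqref{Trace}. The residue formula
\[
\bar\partial(v/s)=(\bar\partial v)/s+2\pi i\,\iota_*\rho
\]
holds for smooth $v$. It extends to $v\in W^{1,p}$ with $p>6$ by approximation, because $1/|s|$ lies in $L^{p'}$ for every $p'<2$. In our case $(\bar\partial v)/s=u$. Applying $\bar\partial$ once more gives
\[
\iota_*\big(\xi+2\pi i\,\bar\partial\rho\big)=0 .
\]
Thus $-2\pi i\rho$ is a weak solution of $\bar\partial\kappa=\xi$. The solution of minimal $L^2$ norm is smooth and satisfies the same bound.
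\end{proof}

\begin{corollary}\label{Poincare}
Every smooth real function $f$ of mean zero on $S$ satisfies
\[
\|f\|_S\le Ck^{1/2}\|df\|_S .
\]
\end{corollary}

\begin{proof}
The form $\xi=f\omega_k^2$ pairs to zero with the constants. By \eqref{AmbientPoincare}, Proposition \ref{Dbar} applies to it with $M=Ck^{1/2}\|f\|_S$. Multiply the equation $f\omega_k^2=\bar\partial\kappa$ by $f$ and integrate by parts.
\end{proof}

\subsection{}

We record a standard way of correcting the type of a closed form.

\begin{lemma}\label{Type}
Let $b$ be a smooth closed real $2$-form on a compact K\"ahler surface. There is a smooth closed real $(1,1)$-form $\theta$ with $\|\theta-b^{1,1}\|_{L^2}\le2\|b^{2,0}\|_{L^2}$.
\end{lemma}

\begin{proof}
Write $b^{2,0}=\sigma_0+\partial a$, with $\sigma_0$ harmonic and $\partial^*a=0$. The Laplacians of $\partial$ and $\bar\partial$ agree, so $\|\bar\partial a\|\le\|\partial a\|\le\|b^{2,0}\|$. Take
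\[
\theta=b-\sigma_0-\bar\sigma_0-d(a+\bar a)=b^{1,1}-\bar\partial a-\partial\bar a. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Lefschetz}]
The $L^2$ norm of a $2$-form on $S$ does not change when the metric is scaled, so we may continue to use $\omega_k$. In this metric,
\[
|\partial\beta|\le Ck^{-3/2},\qquad|\bar\partial\partial\beta|\le Ck^{-2},
\]
and hence $\|\partial\beta\|_S\le C$ and $\|\bar\partial\partial\beta\|_S\le Ck^{-1/2}$.

Let $\psi$ be either $\partial\beta$ or $\bar\partial\partial\beta$. Since $\omega\wedge\beta$ is closed, we have $\omega\wedge\psi=0$. So the Poincar\'e--Lelong formula gives
\[
\int_S\psi\wedge\varphi=\int_X\log|s|\ dd^c(\psi\wedge\varphi).
\]
For a function $\varphi$ and for a $(0,1)$-form $\varphi$, respectively, we have
\[
\partial\bar\partial(\varphi\,\bar\partial\partial\beta)=\bar\partial\partial\beta\wedge\partial\bar\partial\varphi,
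\qquad
\partial\bar\partial(\partial\beta\wedge\varphi)=\bar\partial\partial\beta\wedge\partial\varphi+\partial\beta\wedge\partial\bar\partial\varphi .
\]
By the K\"ahler identities, $\|\partial\varphi\|_0$ and $\|\partial\bar\partial\varphi\|_0$ are at most $\|D\varphi\|_1$. With \eqref{Trace}, we obtain
\begin{equation}\label{Oscillatory}
\Big|\int_S\varphi\,\bar\partial\partial\beta\Big|\le Ck^{-1/2}\|D\varphi\|_1,
\qquad
\Big|\int_S\partial\beta\wedge\varphi\Big|\le C\|D\varphi\|_1 .
\end{equation}

We first make $\beta$ closed under $\bar\partial\partial$. Let $f$ be the real function of mean zero on $S$ that solves the Poisson equation
\[
\bar\partial\partial(f\omega_k)=\bar\partial\partial\beta|_S .
\]
By Proposition \ref{Dbar} and \eqref{Oscillatory}, the right-hand side is $\bar\partial\kappa$ with $\|\kappa\|_S\le Ck^{-1/2}$. Multiplying by $f$ and integrating by parts gives $\|df\|_S^2\le C\|df\|_S\|\kappa\|_S$. With Corollary \ref{Poincare}, this yields
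\[
\|df\|_S\le Ck^{-1/2},\qquad\|f\|_S\le C .
\]

Put $\beta_1=\beta|_S-f\omega_k$ and $\xi=\partial\beta_1$. Then $\xi$ is a $\bar\partial$-closed $(2,1)$-form with $\|\xi\|_S\le C$. A harmonic $(0,1)$-form on $X$ is closed, so it pairs to zero with $\xi$ by Stokes' theorem. If $\varphi$ is orthogonal to the harmonic forms, then \eqref{Oscillatory} and \eqref{AmbientPoincare} give
\[
\Big|\int_S\xi\wedge\varphi\Big|\le C\|D\varphi\|_1+C\|df\|_S\|\varphi\|_S\le C\|D\varphi\|_1 .
\]
By Proposition \ref{Dbar}, there is a $(2,0)$-form $\sigma$ on $S$ with $\bar\partial\sigma=\partial\beta_1$ and $\|\sigma\|_S\le C$. The real form $\beta_1-\sigma-\bar\sigma$ is closed. Lemma \ref{Type} now gives a closed real $(1,1)$-form $\theta_k$ with
\[
\|\theta_k-\beta\|_S\le2\|\sigma\|_S+C\|f\|_S\le C. \qedhere
\]
\end{proof}

\section{K\"ahler forms on surfaces}\label{SectionSurfaces}

Theorem \ref{Surfaces} is the combination of Propositions \ref{Direct}, \ref{Converse} and \ref{Convex} below.

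\subsection{}

A closed form that is $L^2$-close to a positive form need not be positive, and its class need not be nef. We correct it by taking a plurisubharmonic envelope.

\begin{proposition}\label{Envelope}
For each $c>1$ there are $\delta_0,C>0$, depending only on $c$, with the following property. Let $(S,\omega)$ be a compact K\"ahler surface, and put $V=\int_S\omega^2$. Let $\gamma$ be a continuous $(1,1)$-form and $\theta$ a smooth closed real $(1,1)$-form on $S$ such that
\[
c^{-1}\omega\le\gamma\le c\,\omega,\qquad\int_S|\theta-\gamma|^2\,\omega^2\le\delta V,\qquad\delta\le\delta_0 .
\]
Then there is a weak limit $\Theta$ of K\"ahler forms on $S$ such that $\Theta-\theta$ has mass at most $C\delta V$.
\end{proposition}

\begin{proof}
Put $\rho=|\theta-\gamma|^2$. There are $a,b>0$, depending only on $c$, such that pointwise
\begin{equation}\label{Pointwise}
\theta^2\ge(a-b\rho)\,\omega^2,\qquad\theta\wedge\omega\ge(a-b\rho)\,\omega^2,\qquad|\theta|\le b(1+\rho).
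\end{equation}
Take $\delta_0<a/b$. Then the class $\{\theta\}$ has positive square and positive degree, so it is big. It has a Zariski decomposition $\{\theta\}=Z+\{N\}$, where $Z$ is nef and big and $N$ is an effective real divisor, and
\[
\operatorname{vol}\{\theta\}=Z^2\ge\{\theta\}^2 ;
\]
see \cite[Sections 3 and 4]{Boucksom}. Let $u$ be the largest nonpositive $\theta$-plurisubharmonic function, and set
\[
\Theta_0=\theta+dd^cu,\qquad \Theta=\Theta_0-[N],\qquad K=\{u=0\}.
\]
Then $\Theta$ is a positive current with minimal singularities in the nef and big class $Z$. Its Lelong numbers therefore vanish \cite[Section 3]{Boucksom}. By Demailly's regularization theorem \cite{DemaillyReg}, $\Theta$ is a weak limit of K\"ahler forms.

Write $\langle\,\cdot\,\rangle$ for the non-pluripolar product. The measure $\langle\Theta_0^2\rangle$ has total mass $\operatorname{vol}\{\theta\}$, see \cite{BEGZ}. Di Nezza and Trapani \cite[Theorem 3.2 and Corollary 3.4]{DT}, extending a theorem of Berman \cite{Berman}, show that
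\[
\langle\Theta_0^2\rangle=\mathbf{1}_K\,\theta^2,\qquad
\mathbf{1}_K\langle\Theta_0\rangle\wedge\omega'=\mathbf{1}_K\,\theta\wedge\omega'\quad\text{for every K\"ahler form $\omega'$}.
\]
The first identity gives $\int_{S\setminus K}\theta^2\le0$. By \eqref{Pointwise}, it follows that
\[
\int_{S\setminus K}\omega^2\le\frac ba\,\delta V,\qquad\int_{S\setminus K}|\theta|\,\omega^2\le C\delta V .
\]
K\"ahler forms span the $(1,1)$-forms at every point, so the second identity gives $\mathbf{1}_K\langle\Theta_0\rangle=\mathbf{1}_K\theta$. Since $\langle\Theta_0\rangle$ does not charge $N$, we have $\Theta\ge\langle\Theta_0\rangle\ge\mathbf{1}_K\theta$. The positive current $\Theta-\mathbf{1}_K\theta$ satisfies
\[
\int_S(\Theta-\mathbf{1}_K\theta)\wedge\omega\le\int_{S\setminus K}\theta\wedge\omega\le C\delta V .
\]
The result follows, because $\Theta-\theta=(\Theta-\mathbf{1}_K\theta)-\mathbf{1}_{S\setminus K}\theta$.
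\end{proof}

\subsection{}

The timelike condition is open in $\omega$, and is unchanged when $\omega$ is scaled. So every timelike form is timelike with respect to the Chern form of some positive Hermitian line bundle.

\begin{proposition}\label{Direct}
Let $T$ be timelike with respect to the Chern form $\omega$ of $L$, and let $\mathscr{U}$ be a weak neighborhood of $T$. For all large $k$, there are a smooth surface $S\in|kL|$ and a K\"ahler form $\theta$ on $S$ with $[S]\wedge\theta\in\mathscr{U}$.
\end{proposition}

\begin{proof}
Let $c$ be the constant of Proposition \ref{Oscillation}. Fix a small $\delta>0$, and take $\tilde\omega,\tilde T,\tilde\beta,\gamma$ as in that proposition, with $\tilde T$ weakly close to $T$. The form $\tilde\omega$ is the Chern form of another Hermitian metric on $L$. Let $S_k$ be the Donaldson hypersurfaces for this metric, and let $\theta_k$ be the forms that Theorem \ref{Lefschetz} associates with $\tilde\beta$. We measure norms with $\tilde\omega$. By \eqref{Equidistribution},
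\[
\frac1k[S_k]\wedge\tilde\beta\longrightarrow\tilde T,\qquad
\limsup_{k\to\infty}\frac1k\int_{S_k}|\tilde\beta-\gamma|^2\,\tilde\omega^2<\delta .
\]
Since $\theta_k-\tilde\beta$ is bounded in $L^2(S_k)$, both statements remain true with $\theta_k$ in place of $\tilde\beta$.

We have $\int_{S_k}\tilde\omega^2=kL^3$. So, for large $k$, Proposition \ref{Envelope} gives a weak limit $\Theta_k$ of K\"ahler forms on $S_k$ such that $(\Theta_k-\theta_k)/k$ has mass at most $C\delta$. The constant $C$ depends only on $c$. As $c^{-1}\omega\le\tilde\omega\le c\,\omega$, a bound of the same kind holds for the mass with respect to $\omega$. Since $c$ does not depend on $\delta$, the direct image of $\Theta_k/k$ in $X$ is as close to $T$ as we wish. It remains to approximate $\Theta_k/k$ by a K\"ahler form on $S_k$.
\end{proof}

\subsection{}\label{Deformation}

We will need to move a K\"ahler form together with its surface. Let $B$ be the space of smooth members of a very ample linear system on $X$. The spaces $H^{1,1}(S_t,\mathbb{R})$, for $t\in B$, form a smooth real vector bundle $\mathscr{H}$ over $B$. Give each $S_t$ the metric induced by a fixed K\"ahler form on $X$. The harmonic representative $h_{t,\lambda}$ of $\lambda$ has type $(1,1)$ and depends smoothly on $(t,\lambda)\in\mathscr{H}$.

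Let $\theta$ be a K\"ahler form on $S_0$. Write $\theta=h_{0,\{\theta\}}+dd^c\phi|_{S_0}$, with $\phi$ a smooth function on $X$. For $(t,\lambda)$ near $(0,\{\theta\})$, the forms
\[
\theta_{t,\lambda}=h_{t,\lambda}+dd^c\phi|_{S_t}
\]
are K\"ahler, and the current $[S_t]\wedge\theta_{t,\lambda}$ varies continuously. In particular, $\theta$ extends to a smooth family of K\"ahler forms on the nearby surfaces.

\begin{proposition}\label{Converse}
If $S\subseteq X$ is a smooth very ample surface and $\theta$ is a K\"ahler form on $S$, then $[S]\wedge\theta$ is a weak limit of timelike forms.
\end{proposition}

\begin{proof}
Let $s_0$ be an equation of $S$, and let $s'=(s_1,\ldots,s_N)$ be a basis of the space of all sections of $\mathcal{O}_X(S)$. For small $\epsilon>0$, consider the K\"ahler forms given in local frames by
\[
\omega=dd^c\log|s'|,\qquad\omega_\epsilon=dd^c\log|(s_0,\epsilon s')| .
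\]
For $t\in\mathbb{C}^N$, let $S_t$ be the divisor of $s_0+t\cdot s'$. Let $(a_0,a')$ be a standard Gaussian vector in $\mathbb{C}^{1+N}$, and put $t=\epsilon a'/a_0$. By the Poincar\'e--Lelong formula, the expectation of $[S_t]$ is $\omega_\epsilon$.

Extend $\theta$ to a smooth family of K\"ahler forms $\theta_t$ on $S_t$, for $t$ near $0$. Choose a smooth function $g:\mathbb{R}\to[0,1]$ equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Put $\chi(t)=g(\log|t|/\log\epsilon)$, and define
\[
T_\epsilon=\mathbb{E}\Big([S_t]\wedge\big(\chi(t)\theta_t+(1-\chi(t))\,\omega\big)\Big).
\]
This current is closed. It is also smooth, because $T_\epsilon-\omega_\epsilon\wedge\omega$ is the direct image of a smooth compactly supported form under the submersion $\{(x,t):x\in S_t\}\to X$. With probability tending to one, we have $|t|\le\epsilon^{2/3}$ and hence $\chi(t)=1$. So $T_\epsilon\to[S]\wedge\theta$ as $\epsilon\to0$. We show that $(\omega_\epsilon,T_\epsilon)$ is timelike for small $\epsilon$.

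Extend $\theta$ to a Hermitian metric $\beta$ on $X$, and put $\beta_t=\chi(t)\beta+(1-\chi(t))\omega$. We write $P\approx Q$ if
\[
(1-o(1))\,Q\le P\le(1+o(1))\,Q
\]
uniformly as $\epsilon\to0$. On the support of $\chi$ we have $|t|\le\epsilon^{1/3}$, and so $\theta_t\approx\beta|_{S_t}$. By the coarea formula, at each point $x\in X$,
\[
T_\epsilon\approx\mathbb{E}\big([S_t]\wedge\beta_t\big)=\mathbb{E}_x\big(i\xi\wedge\bar\xi\wedge\beta_t\big),
\qquad
\omega_\epsilon=\mathbb{E}_x\big(i\xi\wedge\bar\xi\big).
\]
Here $\mathbb{E}_x$ is the Gaussian expectation over the hyperplane of those $(a_0,a')$ for which $a_0s_0+\epsilon a'\cdot s'$ vanishes at $x$. The covector $\xi$ is the differential of this section at $x$, multiplied by a factor independent of $(a_0,a')$.

On this hyperplane, $a_0$ is a centered complex Gaussian of some variance $v_x^2>0$. The covariance of $a'$ is at most the identity, and has eigenvalue $1$ with multiplicity at least $N-1$. Hence the second moment of $\log|t|-\log(\epsilon/v_x)$ is bounded, uniformly in $x$ and $\epsilon$. Let $\chi_x$ and $\beta_x$ be the values of $\chi(t)$ and $\beta_t$ for $|t|=\epsilon/v_x$. Then
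\[
\mathbb{E}_x|\chi(t)-\chi_x|^2=O\big(|\log\epsilon|^{-2}\big),\qquad
\pm(\beta_t-\beta_x)\le C|\chi(t)-\chi_x|\,\beta_x .
\]
For each tangent vector $w$ at $x$, the Gaussian $\xi(w)$ satisfies $\mathbb{E}_x|\xi(w)|^4=2(\mathbb{E}_x|\xi(w)|^2)^2$. So the Cauchy--Schwarz inequality gives
\[
\mathbb{E}_x\big(|\chi(t)-\chi_x|\,i\xi\wedge\bar\xi\big)\le o(1)\,\omega_\epsilon,
\qquad\text{and hence}\qquad
T_\epsilon\approx\omega_\epsilon\wedge\beta_x .
\]

Direct differentiation shows that $\omega_\epsilon-\alpha\omega$ is semipositive of rank at most one, where
\[
\alpha=\frac{\epsilon^2|s'|^2}{|s_0|^2+\epsilon^2|s'|^2}.
\]
The forms $\beta_x$ are uniformly comparable with $\omega$. By the min-max principle, the eigenvalues $0<b_1\le b_2\le b_3$ of $\beta_x$ with respect to $\omega_\epsilon$ therefore satisfy
\[
(C\alpha)^{-1}\le b_2\le b_3\le C\alpha^{-1}.
\]
Thus $\sigma_2/\sigma_1^2$ has a uniform positive lower bound for the pair $(\omega_\epsilon,\omega_\epsilon\wedge\beta_x)$. The eigenvalues of $T_\epsilon$ differ from those of $\omega_\epsilon\wedge\beta_x$ by factors $1+o(1)$. By \eqref{HeronIdentity}, the pair $(\omega_\epsilon,T_\epsilon)$ is timelike at every point once $\epsilon$ is small.
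\end{proof}

\subsection{}

Let $\mathscr{K}$ be the weak closure of the set of timelike forms. By Propositions \ref{Direct} and \ref{Converse}, it is also the closure of the second set in Theorem \ref{Surfaces}.

\begin{proposition}\label{Convex}
The cone $\mathscr{K}$ is convex.
\end{proposition}

\begin{proof}
Let $T_1,T_2$ be timelike with respect to Chern forms of $L_1,L_2$. We show that $T_1+T_2\in\mathscr{K}$. By Proposition \ref{Direct}, for all large $k_1,k_2$ we can approximate $T_i$ by $[S_i]\wedge\theta_i$, with $S_i\in|k_iL_i|$. By Section \ref{Deformation}, we may assume that $S_1$ and $S_2$ meet transversally along a smooth connected curve $E$. The ratio of $\int_E\theta_1$ to $\int_E\theta_2$ is close to
\[
\frac{k_2\,\{T_1\}\cdot L_2}{k_1\,\{T_2\}\cdot L_1}.
\]
After choosing $k_1/k_2$ suitably and multiplying $\theta_2$ by a number close to one, we may assume that the two integrals are equal. By the Mayer--Vietoris sequence, there is then a closed real $2$-form $\Gamma$ on a neighborhood of $S_1\cup S_2$ such that $\theta_i=\Gamma|_{S_i}+da_i$, for smooth real $1$-forms $a_i$ on $S_i$.

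We keep these data fixed, together with a K\"ahler form $\omega$ on $X$, and let $\delta>0$. Since $E$ has real codimension two in $S_i$, a logarithmic cutoff gives a smooth function $0\le\chi\le1$ on $X$, vanishing near $E$, with
\[
\|1-\chi\|_{L^2(S_i)}+\|d\chi\|_{L^2(S_i)}<\delta .
\]
The forms $\chi a_1$ and $\chi a_2$ have disjoint supports, so they are restrictions of one smooth real $1$-form $a$ on $X$. Put $b=\Gamma+da$. Similarly, by patching fixed positive extensions of the $\theta_i$, we obtain a Hermitian metric $\gamma$ on $X$ that restricts to $\theta_i$ on $S_i\cap\operatorname{supp}\chi$. It satisfies $c^{-1}\omega\le\gamma\le c\,\omega$, with $c$ independent of $\delta$. Both $b-\theta_i$ and $\gamma-\theta_i$ are $O(\delta)$ in $L^2(S_i)$.

Let $S$ be a smooth member of $|k_1L_1+k_2L_2|$ tending to $S_1+S_2$. The convergence is smooth away from $E$, and no area concentrates on $E$. So, for $S$ close enough, we have $\|b-\gamma\|_{L^2(S)}=O(\delta)$, and $[S]\wedge\gamma$ is weakly close to $([S_1]+[S_2])\wedge\gamma$. By Lemma \ref{Type}, there is a closed real $(1,1)$-form on $S$ within $O(\delta)$ of $\gamma$ in $L^2$. By Proposition \ref{Envelope}, there is then a limit of K\"ahler forms on $S$ within $O(\delta)$ of $\gamma$ in mass. Letting $\delta\to0$ shows that $[S_1]\wedge\theta_1+[S_2]\wedge\theta_2$ lies in $\mathscr{K}$.
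\end{proof}

\section{Approximation by algebraic curves}\label{SectionLast}

\subsection{}

Let $X$ be a smooth Fano or Calabi--Yau threefold, and let $L$ be ample. Let $B$ be the space of smooth members of $|kL|$, and let $\mathscr{H}$ be the bundle of Section \ref{Deformation}. For $t\in B$ and $\lambda\in H^{1,1}(S_t)$, contraction with Kodaira--Spencer classes defines a linear map
\[
\mu_\lambda:H^0(S_t,N_{S_t/X})\longrightarrow H^2(S_t,\mathcal{O}_{S_t}).
\]
We use the following results from \cite[Sections 1 and 2]{Voisin}. The second is Green's criterion for the density of Noether--Lefschetz loci. See \cite{Mason} for a recent study of these loci on Fano and Calabi--Yau threefolds.

\begin{theorem}[Voisin]\label{NL}
Let $k$ be sufficiently large.
\begin{enumerate}[(1)]
\item For general $t\in B$, there is $\lambda\in H^{1,1}(S_t)$ such that $\mu_\lambda$ is surjective.
\item If $\lambda$ is real and $\mu_\lambda$ is surjective, then the map $\mathscr{H}\to H^2(S_t,\mathbb{R})$, defined near $t$ by parallel transport, is a submersion at $(t,\lambda)$.
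\end{enumerate}
\end{theorem}

\begin{proposition}\label{Algebraic}
Let $k$ be sufficiently large. For every smooth $S\in|kL|$ and every K\"ahler form $\theta$ on $S$, the current $[S]\wedge\theta$ satisfies condition (2) of Theorem \ref{Main}.
\end{proposition}

\begin{proof}
Surjectivity of $\mu_\lambda$ is a Zariski open condition on $\lambda$. By Theorem \ref{NL}(1), it therefore holds on a dense subset of $H^{1,1}(S_t,\mathbb{R})$ for general $t$, and so on a dense subset of $\mathscr{H}$. A submersion is open. Hence, by Theorem \ref{NL}(2), the pairs $(t,\lambda)$ with $\lambda$ rational are dense in $\mathscr{H}$.

By Section \ref{Deformation}, we may thus assume that the class of $\theta$ is rational. A multiple $m_0\theta$ is then the Chern form of a positive Hermitian line bundle $F$ on $S$. There are divisors $C_m\in|mF|$ with
\[
\frac{1}{mm_0}[C_m]\longrightarrow\theta\quad\text{on }S,
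\]
by \cite{SZ}. For large $m$ the system $|mF|$ is very ample, and by Bertini's theorem a small perturbation makes $C_m$ smooth and irreducible.
\end{proof}

\subsection{}

We can now prove the results on curves stated in the introduction.

\begin{proof}[Proof of Theorem \ref{Main}]
Propositions \ref{Direct} and \ref{Algebraic} show that every timelike form satisfies (2). Hence (1) implies (2). Clearly (2) implies (3).

Since $\mathscr{K}$ is a closed convex cone, it remains to show that $[C]\in\mathscr{K}$ whenever $C$ is a nef curve on a smooth very ample surface $S$. Let $H$ be an effective ample divisor on $S$. Then $mC+H$ is ample for all $m\ge0$, so $[C]$ is a limit of positive multiples of effective very ample divisors on $S$. Such a divisor, with equation $s_0$, is the limit as $\epsilon\to0$ of the K\"ahler forms $dd^c\log|(s_0,\epsilon s')|$ on $S$, where $s'$ is a basis of its linear system. Proposition \ref{Converse} now gives $[C]\in\mathscr{K}$.
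\end{proof}

\begin{proof}[Proof of Corollary \ref{Pinching}]
By Lemma \ref{Heron}(2), the forms that are timelike with respect to $\omega$ at a point make up an open round cone. Its axis is $\omega^2$, and its half-angle has sine $1/\sqrt3$. Since $|\omega^2|_\omega=\sqrt{12}$, the closure of the cone contains the closed ball of radius $2$ about $\omega^2$.

In case (2), the eigenvalues of $\gamma^2$ are proportional to the reciprocals of those of $\gamma$. Their square roots differ by a factor of at most two, and so satisfy the weak triangle inequalities.

In both cases we therefore have a continuous closed form $T$ with values in the closed cone. For $\epsilon>0$, the form $T+\epsilon\omega^2$ takes values in the open cone. The heat operator of $\omega$ approximates it uniformly by smooth closed real $(2,2)$-forms, which are eventually timelike. Theorem \ref{Main} applies.
\end{proof}

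\begin{remark}
Voisin proves Theorem \ref{NL} for every uniruled threefold with $H^2(X,\mathcal{O}_X)=0$, provided that $K_X\cdot L^2<0$. On such a threefold, the proof above shows that $\mathrm{HC}^+$ holds for every form that is timelike with respect to a K\"ahler form $\omega$ with $K_X\cdot\{\omega\}^2<0$. When $K_X$ is ample and $k$ is large, the target of $\mu_\lambda$ has larger dimension than its source. Theorem \ref{Surfaces} still holds in that case, but we do not know whether all timelike forms are limits of effective cycles.
\end{remark}

\end{document}
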